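\documentclass[reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{subsection}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\DeclareMathOperator{\Sht}{Sht}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Eis}{Eis}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\str}{str}
\newcommand{\A}{\mathbf A}
\newcommand{\C}{\mathbf C}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\PP}{\mathbf P}
\newcommand{\TT}{\mathbb T}
\newcommand{\rH}{\mathrm H}
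\newcommand{\sF}{\mathsf F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\ol}{\overline}
\newcommand{\bchi}{\boldsymbol\chi}

\title{The higher arithmetic inner product formula for unitary groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The higher theta series of Feng--Yun--Zhang lift a cusp form on $U(m,m)$ over a function field to a cycle of middle dimension on the moduli stack of rank $2m$ Hermitian shtukas with $r$ legs. We prove the higher arithmetic inner product formula for all $m$ and $r$. For an everywhere unramified form with geometrically irreducible parameter, and an explicit infinite set of primes $\ell$, it expresses the $\ell$-adic height of the lift as the $r$th central derivative of the standard $L$-function. We deduce that the first nonzero class in this sequence spans the determinant of the Selmer group. The proof uses no higher Siegel--Weil formula. A computation with flops relates the lifts for different $r$, and congruences with anticyclotomic twists then reduce the formula to the case of no legs, even when the central value vanishes.
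\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Rallis inner product formula expresses the norm of a theta lift as a value of an $L$-function. Over a function field the theta lift is the first term in a sequence of algebraic cycles, indexed by the number $r$ of legs of a shtuka. In this paper we compute the norms of the whole sequence. They are the successive central derivatives of the same $L$-function.

\subsection{Number theory background}

Kudla's program \cite{Kud} reaches the first central derivative of a standard $L$-function in three steps: an arithmetic Siegel--Weil formula, the modularity of a generating series of special cycles, and an inner product formula for the heights of the resulting theta lifts. The last step is the one that bears on the Beilinson--Bloch Conjecture. For unitary Shimura varieties it was carried out, under local hypotheses, by Li--Liu \cite{LL}.

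Yun--Zhang \cite{YZ} discovered that cycles on shtukas for $\mathrm{PGL}_2$ see derivatives of every order. To extend this to higher rank, Feng--Yun--Zhang proved a higher Siegel--Weil formula for non-singular coefficients \cite{FYZ1} and constructed higher theta series \cite{FYZ2}. Modularity was proved on the generic locus, first in cohomology \cite{FYZ3} and then in the Chow group by Feng--Khan \cite{FK}, and finally without restriction \cite{FYZ4}. Feng--Khan name a higher arithmetic inner product formula as a possible next application, and remark that the generic locus should suffice for it \cite[\S\S1.1--1.2]{FK}. This formula is our main result.

\subsection{Main result}

Let $\nu\colon X'\to X$ be an \'etale double cover of smooth, projective, geometrically connected curves over $k=\mathbf F_q$, of characteristic $p>2$. Let $\sigma$ be its involution and $g_X$ the genus of $X$. Fix $m\ge1$ and put $n=2m$.

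\subsubsection{Higher theta lifts}
Let $\Sht^r=\Sht^r_{U(n)}$ be the stack of Hermitian shtukas
\[
\cF_0\dashrightarrow\cF_1\dashrightarrow\cdots\dashrightarrow\cF_r\cong{}^\tau\cF_0
\]
of rank $n$, where the $i$th step is a lower modification of length one at $x_i\in X'$ and an upper one at $\sigma x_i$. It is a Deligne--Mumford stack, smooth and separated over $(X')^r$, of total dimension $nr$ \cite[\S6]{FYZ1}. It is empty for odd $r$, so \emph{$r$ will always be even}.

Let $G=U(m,m)$, so that $\Bun_G$ classifies skew-Hermitian bundles $\cG$ of rank $2m$. For a Lagrangian sub-bundle $\cE\subset\cG$ with extension class $e_{\cG,\cE}$, the higher theta series is
\[
Z^r(\cG)=q^{n\deg\cE/2}\sum_a\psi(\langle e_{\cG,\cE},a\rangle)\,[\cZ^r_\cE(a)]\ \in\ \CH_{mr}(\Sht^r)_\C .
\]
Here $\psi$ is a nontrivial character of $k$, $a$ runs over Hermitian forms on $\cE$, and $[\cZ^r_\cE(a)]$ is the virtual class of the special cycle. In the notation of \cite{FYZ2,FK}, we have taken $\mathfrak L$ and the auxiliary Hecke character to be trivial, and dropped a constant power of $q$. The modularity theorem \cite{FYZ4} says that the right side is independent of $\cE$. The \emph{higher theta lift} of a cusp form $f$ on $\Bun_G(k)$ is the finite sum
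\[
\vartheta^r(f)=\sum_{\cG}\frac{f(\cG)}{\#\mathrm{Aut}(\cG)}\,Z^r(\cG).
\]
The Petersson product $\langle f,f'\rangle$ is formed with the same weights.

\subsubsection{The height pairing}
The stack $\Sht^r$ is not proper, so intersection numbers need a definition. For a dense open $U\subset X'$, let $\Sht^r_U$ be the part of $\Sht^r$ over $U^r$. Fix a prime $\ell\ne p$ and identify $E=\ol\Q_\ell$ with $\C$. A class in $\rH^{nr}(\Sht^r_{U,\bar k},E)$ is \emph{interior} if it comes from $\rH^{nr}_c$. Two interior classes have a canonical pairing $\langle\alpha,\alpha'\rangle_U$: lift one of them to $\rH_c^{nr}$ and integrate its product with the other. For a smooth proper family over a curve, this is the usual $\ell$-adic description of Beilinson's height pairing.

\subsubsection{The inner product formula}
By \cite{Laf18}, a cuspidal Hecke eigenform $f$ has a \emph{parameter} $\rho$, a semisimple local system of rank $n$ on $X'$. We normalize it so that the standard $L$-function is $L(s+\frac12,f)=L(s,\rho)$. We call $\ell$ \emph{admissible} if $\ell\nmid 2p$ and some $\gamma\in\pi_1(X')$ acts trivially on $\Z_\ell(1)$ and has no eigenvalue $1$ on $\rho$. The second condition holds, for example, if the geometric monodromy group has nontrivial center. For geometrically irreducible $\rho$ there are always infinitely many admissible primes (Lemma \ref{lem:adm}).

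\begin{thm}[Higher arithmetic inner product formula]\label{thm:main}
Let $f,f'$ be cusp forms on $\Bun_G(k)$ with the same geometrically irreducible parameter $\rho$, and let $\ell$ be admissible. For every sufficiently small $\sigma$-stable dense open $U\subset X'$ and every even $r\ge0$, the classes of $\vartheta^r(f)$ and $\ol{\vartheta^r(f')}$ are interior on $\Sht^r_U$, and
\[
\big\langle\vartheta^r(f),\ol{\vartheta^r(f')}\big\rangle_U
=\frac{q^{n^2(g_X-1)}\langle f,f'\rangle}{(\log q)^r}\cdot
\frac{d^r}{ds^r}\Big|_{s=0}\Big(q^{n(2g_X-2)s}\,L(s+\tfrac12,f)\Big).
\]
\end{thm}

The bar conjugates the coefficients of a cycle. Nothing is assumed about the order of vanishing.

Put $M=\rH^1(X'_{\bar k},\rho)$. Its Frobenius invariants form the Selmer group $\Sel(\rho)=\rH^1(X',\rho)$. We will see that the class of $\vartheta^r(f)$ lies in the tensor product of $M^{\otimes r}$ with a space of cusp forms on $U(n)$.

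\begin{cor}\label{cor:main}
In the situation of Theorem \ref{thm:main}, suppose $f\neq0$.
\begin{enumerate}
\item The class of $\vartheta^r(f)$ on $\Sht^r_U$ is nonzero if and only if $r\ge\dim\Sel(\rho)$. This dimension is even, and for $r=\dim\Sel(\rho)$ the class is a cusp form tensored with a generator of $\bigwedge^r\Sel(\rho)$.
\item The order of $L(s,f)$ at $s=\frac12$ is the least $r$ for which $\vartheta^r(f)$ has nonzero height. For this and all larger even $r$, we have $\vartheta^r(f)\ne0$ in $\CH_{mr}(\Sht^r)_\C$.
\end{enumerate}
\end{cor}

\subsection{Discussion}

The closest earlier results concern $m=1$. Besides \cite{YZ}, they are due to Chen--Howard \cite{CH} and Feng--Howard--Mkrtchyan \cite{FHM}, who compute the intersection of $\vartheta^r(f)$ with a proper special cycle on $\Sht^r_{U(2)}$. Their route is the doubling method together with the higher Siegel--Weil formula in corank at most one. For larger $m$, doubling produces terms of higher corank, whose special cycles are not expected to be proper \cite[\S1.1]{FHM}. To our knowledge no case of Theorem \ref{thm:main} with $m\geq2$ and $r>0$ was known.

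The use of Clifford algebras to organize higher derivatives is due to Liu--Wang \cite{LW}; see also \cite{SLiu}. They work with periods of Hecke eigensheaves for split groups, and Wang \cite{Wang} related their classes to special cycles, obtaining a formula for Rankin--Selberg cycles. The linear algebra in \S\ref{sec:cliff} is a version of theirs. Our argument uses no eigensheaves.

Theorem \ref{thm:main} is a statement about the generic locus. We make no claim about components of $\vartheta^r(f)$ supported over the complement of $U^r$. We also do not treat ramified forms. In the unramified case the root number is $+1$, so odd analytic ranks do not occur.

\subsection{Commentary on the proof}

We never intersect two special cycles.

\subsubsection{Flops}
Exchanging two adjacent legs is a flop of $\Sht^r$. Because $n=2m$, the flop of a special cycle differs from that cycle by a projective bundle over the special cycle with two fewer legs. Together with invariance under partial Frobenius, this says that the classes $\vartheta^r(f)$ form a twisted trace on the Clifford algebra of $M$. Such a trace is unique up to a scalar. If $L(\frac12,f)\neq0$, the classical Rallis formula determines the norm of the scalar.

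\subsubsection{Congruences}
The main case is $L(\frac12,f)=0$. Then the classical formula reads $0=0$, and the relations above do not exclude that every lift vanishes. Here we twist the cycles by ramified anticyclotomic characters of $\ell$-power order. The twist changes only a coefficient system on the legs, so the twisted classes have uniformly bounded denominators. We choose the conductors by Chebotarev so that the twisted central values converge to a nonzero power series. The difference between the two sides of the formula is then a power series killed by a nonzero one.

This limit process is in the spirit of Taylor--Wiles patching, of Sweeting's patching of Euler systems \cite{Swe}, and of the horizontal $p$-adic $L$-functions of Kriz--Nordentoft \cite{KN}. The non-vanishing comes from a height pairing of Mazur--Tate type \cite{MT}.

\subsection{Outline}
After fixing notation in \S\ref{sec:not}, we develop the linear algebra in \S\ref{sec:cliff}. In \S\ref{sec:coh} we isolate the $\rho$-part of the cohomology of shtukas, and in \S\ref{sec:cyc} we show that special cycles define Clifford traces on it. The case of no legs is treated in \S\ref{sec:rallis}, and the families of twists are constructed in \S\ref{sec:def}. The main theorem is proved in \S\ref{sec:proof}.

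\section{Notation and conventions}\label{sec:not}

\subsection{Sheaves}
We assume $\ell\nmid2p$. Frobenius elements are geometric, and $\tau^*=\tau^\vee(1)$ for a local system $\tau$. The cohomology of a stack of shtukas is taken over $\bar k$, with Tate twists omitted. Its compactly supported cohomology is the colimit over open substacks of finite type.

\subsection{Groups}
Let $F'/F$ be the extension of function fields, $\eta$ its quadratic character, and $\A$ the adeles of $F$. Fix a Hermitian bundle $\cF^0$ of rank $n$ with generic fiber $V$. As in \cite{FYZ1}, Hermitian forms take values in differentials. Let $H=U(V)$, and let $K\subset H(\A)$ be the stabilizer of $\cF^0$. Writing $[H]=H(F)\backslash H(\A)$, we have $\Sht^0=\Bun_H(k)=[H]/K$, and similarly $\Bun_G(k)=[G]/K_G$. The groups $K$ and $K_G$ have volume one.

A smooth function $\Psi$ on $[G]$ has Fourier coefficients $\Psi_T(g)$ along the unipotent radical of the Siegel parabolic, indexed by Hermitian $m\times m$ matrices $T$. Let $\omega$ be the Weil representation on $\cS(V_\A^m)$ for $\psi\circ\mathrm{Res}$ and trivial splitting characters. Let $\phi^0$ be the characteristic function of the lattice given by $\cF^0$. At a split place $v$ we have $G_v\cong H_v\cong\GL_n(F_v)$, and a partial Fourier transform identifies $\omega_v$ with $\cS(M_n(F_v))$, where
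\begin{equation}\label{eq:GJ}
\omega(g,h)\phi(z)=|\det g/\det h|^{n/2}\phi(h^{-1}zg),\qquad \phi^0_v=\mathbf 1_{M_n(\cO_v)}.
\end{equation}

\subsection{Parameters}
Let $\TT$ be the tensor product of the spherical Hecke algebras of $H$ at the split places. A Weil sheaf $\tau$ of rank $n$ defines a character $t\mapsto t(\tau)$ at the split places where it is lisse, with Satake parameter $q_w^{1/2}\tau(\Frob_w)$. We normalize this so that the operator $T_w$, which sums over the modifications allowed at a leg $w$, has eigenvalue $q_w^m\tr(\Frob_w\mid\tau)$. A smooth function on $[H]$ \emph{has parameter $\tau$} if it is an eigenfunction for this character at almost all split places.

By \eqref{eq:GJ} there is an isomorphism $t\mapsto t_G$ onto the Hecke algebra of $G$ with the following property: when the theta kernel of $\phi^0$ is integrated against functions on $G$ and on $H$, applying $t$ to the second is the same as applying $t_G$ to the first. We use it to define parameters on $G$. The other natural convention replaces $\rho$ by $\sigma^*\rho$, which changes neither the $L$-function nor $M$.

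From now on $\rho$ is as in Theorem \ref{thm:main}. It comes from a homomorphism to ${}^LH=\GL_n\rtimes\mathrm{Gal}(F'/F)$, so it carries a perfect pairing
\[
\beta\colon\rho\otimes\sigma^*\rho\to E(1),
\]
which is antisymmetric because $n$ is even. By \cite{Laf02}, $\rho$ is pure of weight $-1$.

\begin{lemma}\label{lem:cusp}
A smooth function on $[H]$ with irreducible parameter is a cusp form.
\end{lemma}
\begin{proof}
Otherwise a minimal nonzero constant term is a cuspidal function on a proper Levi subgroup. The Hecke algebra of the Levi at a split place is finite over that of $H$. So this function is finite under the center, and its Hecke translates contain an eigenform. The parameter of that eigenform \cite{Laf18} gives a reducible sheaf with the given Frobenius classes at almost all split places. These places have density one in $X'$, which contradicts Chebotarev's theorem.
\end{proof}

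Let $\cA$ be the space of functions on $\Bun_H(k)$ with parameter $\rho$. It is finite-dimensional and consists of finitely supported functions. Its complex conjugate $\ol\cA$ is the corresponding space for $\rho^*$.

\begin{lemma}\label{lem:adm}
There are infinitely many admissible primes.
\end{lemma}
\begin{proof}
The sheaf $\rho_0=\rho(-\frac12)$ has determinant of finite order. So its geometric monodromy group $\mathbf G$ has finite index in its arithmetic monodromy group \cite[1.3.12]{Del}. The index divides the number $d$ of components of the latter, which is independent of $\ell$ \cite[Proposition 6.14]{LP}. By Zsigmondy's theorem, there are infinitely many $\ell\nmid 2pd$ for which the order $o$ of $q$ modulo $\ell$ is divisible by $2d$.

Let $a\in\widehat\Z$ have component $0$ at $\ell$ and $o$ at the other primes. Then $q^a=1$ and $(q^{1/2})^a=-1$ in $E$. So the elements of degree $a$ in $\pi_1(X')$ act trivially on $\Z_\ell(1)$, and their images under $\rho$ are Zariski dense in $-\mathbf G$. As $-1\in-\mathbf G$, one of them has no eigenvalue $1$.
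\end{proof}

\subsection{Twists}\label{ss:twists}
Let $\cO$ be the ring of integers in a sufficiently large finite extension of $\Q_\ell$. A coefficient ring $R$ will be either $E$ or $\cO[\Delta]$, with $\Delta$ a finite abelian $\ell$-group.

For a finite set $S$ of split places, let $J_S$ be the Picard stack of line bundles on $X'$ with trivialized norm and a compatible trivialization along $S$. It has two components, and $J_S(k)$ is a quotient of $[U(1)]$. A \emph{twist} is a pair $(S,\chi)$, where $\chi\colon J_S(k)\to R^\times$ is a character of $\ell$-power order. The Lang isogeny gives a multiplicative local system $\mathcal C_\chi$ on $J_S$ with trace function $\chi$. Let $\cL_\chi$ be its pullback along $x\mapsto\cO_{X'}(\sigma x-x)$. There is a symmetric trivialization of $\cL_\chi\otimes\sigma^*\cL_\chi$. Multiplying a function on $[H]$ by $\chi\circ\det$, or a function on $[G]$ by $(\chi\circ\det)^{-1}$, tensors its parameter with $\cL_\chi$.

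Let $\phi_{S,\chi}$ be $\phi^0$ outside $S$, and $\mathbf 1_{\GL_n(\cO_v)}\cdot(\chi_v\circ\det)$ at $v\in S$ in the model \eqref{eq:GJ}. It is an $R$-valued function on $V_\A^m$, since $\cO$ contains $1/p$ and the $p$th roots of unity. By \eqref{eq:GJ},
\[
\Theta_{S,\chi}(g,h)=\chi(\det h/\det g)\sum_{e\in V^m}(\omega(g)\phi_{S,\chi})(h^{-1}e)
\]
is a function on $\Bun_G(k)\times\Bun_H(k)$, and it matches $t_G$ with $t$ away from $S$. So for $R=E$ and $f$ with parameter $\rho$, we have
\[
\theta_{S,\chi}(f):=\int_{[G]}f(g)\,\Theta_{S,\chi}(g,\cdot)\,dg\ \in\ \ol\cA .
\]

\section{Clifford traces}\label{sec:cliff}

This section is linear algebra; compare \cite{LW}. Let $M$ be a module over a ring containing $\frac12$ and $\sqrt{-1}$, with a symmetric bilinear form $(\,,)$ and an isometric automorphism $\sF$.

\subsection{Definition and uniqueness}

\begin{defn}
A \emph{Clifford trace} on $M$ is a sequence of multilinear forms $z_r$ on $M^r$, for $r=0,2,4,\dots$, such that
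\begin{align}
z_r(\dots,y,y',\dots)+z_r(\dots,y',y,\dots)&=(y,y')\,z_{r-2}(\dots),\label{eq:C}\\
z_r(\sF y_1,y_2,\dots,y_r)&=-z_r(y_2,\dots,y_r,y_1).\label{eq:F}
\end{align}
A \emph{double trace} is a family of forms $z_{r,r'}(y_1,\dots,y_r;y'_1,\dots,y'_{r'})$ which is a Clifford trace in each set of variables when the other set is fixed.
\end{defn}

Moving $y_1$ to the end by \eqref{eq:C} and then applying \eqref{eq:F} gives
\begin{equation}\label{eq:W}
z_r((1-\sF)y_1,y_2,\dots,y_r)=\sum_{j=2}^r(-1)^j(y_1,y_j)\,z_{r-2}(y_2,\dots,\widehat{y_j},\dots,y_r).
\end{equation}

\begin{lemma}\label{lem:unique}
Let $M$ be a finite-dimensional $E$-vector space, $z$ a Clifford trace on it, and $d=\dim M^\sF$.
\begin{enumerate}
\item If $1-\sF$ is invertible on the radical of $M$, then $z$ factors through the quotient by the radical.
\item Suppose $M\neq0$ is nondegenerate and $z\ne0$. Then $d$ is even, $z_r\ne0$ if and only if $r\ge d$, and $z_d$ generates $\bigwedge^dM^\sF\subset M^{\otimes d}\cong(M^{\otimes d})^\vee$.
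\end{enumerate}
In particular, a double trace with $z_{0,0}=0$ on a nondegenerate $M$ vanishes if $d$ is zero or odd.
\end{lemma}
\begin{proof}
Part (1) follows from \eqref{eq:C} and \eqref{eq:W}. For (2), let $r$ be minimal with $z_r\ne0$. Then $z_r$ is alternating by \eqref{eq:C}, and kills $(1-\sF)M=(M^\sF)^\perp$ by \eqref{eq:W}. So $z_r\in\bigwedge^rM^\sF$. For $y_1\in M^\sF$, equation \eqref{eq:W} in $r+2$ variables says that $y_1\wedge z_r=0$. Hence $r=d$. The later terms are nonzero by \eqref{eq:C}. For the last assertion, apply (2) first to $z_{\bullet,0}$ and then to the second set of variables.
\end{proof}

\subsection{The standard double trace}
Suppose $M$ is free of finite rank $D$, possibly degenerate. Let $\iota_y$ be contraction with $(y,\cdot)$ on $\bigwedge^*M$, and put
\[
a(y)=y\wedge{}+\tfrac12\iota_y,\qquad a'(y)=\sqrt{-1}\,\big(y\wedge{}-\tfrac12\iota_y\big).
\]
The anticommutators are $\{a(y),a(y')\}=\{a'(y),a'(y')\}=(y,y')$ and $\{a(y),a'(y')\}=0$. Since the supertrace vanishes on supercommutators, the formula
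\[
\Xi_M(y_1,\dots,y_r;y_1',\dots,y'_{r'})=\str\Big(a(y_r)\cdots a(y_1)\,a'(y'_{r'})\cdots a'(y'_1)\,\sF\ \Big|\ {\textstyle\bigwedge^*M}\Big)
\]
defines a double trace. It commutes with change of ring, and its $(0,0)$ term is $\det(1-\sF\mid M)$. For an $\sF$-stable orthogonal decomposition $M=M_1\oplus M_2$, we have
\begin{equation}\label{eq:restrict}
\Xi_M|_{M_1}=\det(1-\sF\mid M_2)\,\Xi_{M_1}.
\end{equation}

\begin{lemma}\label{lem:norm}
If $M$ is an $E$-vector space with an orthonormal basis $(e_i)$, then
\[
\sum_{i_1,\dots,i_r}\Xi_M(e_{i_1},\dots,e_{i_r};e_{i_1},\dots,e_{i_r})
=\frac1{(\log q)^r}\frac{d^r}{ds^r}\Big|_{s=0}\Big(q^{Ds/2}\det(1-q^{-s}\sF\mid M)\Big).
\]
\end{lemma}
\begin{proof}
Moving each $a'(e_{i_j})$ next to $a(e_{i_j})$ costs the sign $(-1)^{r/2}$. The operator $\sum_ia(e_i)a'(e_i)$ acts on $\bigwedge^jM$ by $\sqrt{-1}\,(D/2-j)$. So both sides equal $\sum_j(-1)^j(D/2-j)^r\tr(\sF\mid\bigwedge^jM)$.
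\end{proof}

\section{Cohomology of shtukas}\label{sec:coh}

In this section we split off the $\rho$-part of the cohomology of $\Sht^r$ and describe the geometric operators on it. Write $\pi\colon\Sht^r\to(X')^r$ for the leg map and $\cH^j_r=R^j\pi_!E$.

\subsection{Geometric operators}\label{ss:ops}
The \emph{partial Frobenius} $\Fr_1\colon\Sht^r\to\Sht^r$ sends $(\cF_0,\dots,\cF_r)$ to $(\cF_1,\dots,\cF_r,{}^\tau\cF_1)$.

For $1\le i<r$, forgetting $\cF_i$ is a small birational map to a stack in which the legs $x_i$ and $x_{i+1}$ play symmetric roles. So $\Sht^r$ resolves that stack in two ways. The \emph{flop} $\Phi_i$ is the closure of the graph of the resulting birational involution. It is a proper correspondence covering the transposition of $x_i$ and $x_{i+1}$.

Let $P_i\subset\Sht^r$ be the locus where $x_{i+1}=\sigma x_i$ and $\cF_{i+1}=\cF_{i-1}$. It is a $\PP^{n-1}$-bundle over $X'\times\Sht^{r-2}$. Restriction to $P_i$ followed by integration defines an \emph{annihilation} operator $A_i$, from $r$ legs to $r-2$ legs. Let $C_i$ be its transpose. All these operators commute with Hecke operators away from the legs.

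\subsection{The local model}\label{ss:local}
Let $Y_n$ and $Y_n^+$ be the two small resolutions of the cone of $n\times n$ matrices $B$ of rank at most one. Each is the total space of $\cO(-1)^{\oplus n}$ over $\PP^{n-1}$. Call the zero sections $P$ and $P^+$, and the flop $\Phi$. The matrices supported in an $m\times m$ block give $Y_m\subset Y_n$ and $Y_m^+\subset Y_n^+$.

Stacks of shtukas are \'etale locally isomorphic to Schubert varieties in Beilinson--Drinfeld Grassmannians, compatibly with forgetting $\cF_i$ \cite[\S2, \S12]{Laf18}. Near $P_i$, the relative position of $\cF_{i-1}$ and $\cF_{i+1}$ is $1+B/(z-\sigma x_{i+1})$ in a local coordinate $z$, where $B$ has rank at most one and $\tr B=\sigma x_{i+1}-x_i$. Thus $\Phi_i$ is modeled on the product of $\Phi$ with a smooth variety. The locus $\tr B=0$ in $Y_n$ is $T^*\PP^{n-1}$, so on the fibers of $\pi$ we have
\begin{equation}\label{eq:AC}
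A_iC_i=(-1)^{n-1}n=-n .
\end{equation}

\begin{lemma}\label{lem:flop}
As cycle classes with supports, $\Phi[P]=-[P^+]$ and $\Phi[Y_m]=[Y_m^+]-(-1)^m[P^+]$.
\end{lemma}
\begin{proof}
The two classes are supported on $P^+$ and $Y_m^+\cup P^+$ respectively. All these varieties have dimension $n-1$, so we need only find the coefficients of $[P^+]$. We compute equivariantly for the scaling action, with parameter $\hbar$ and hyperplane classes $h,h_+$. Then
\[
[P]=(\hbar-h)^n,\qquad [Y_m]=h^m(\hbar-h)^m,\qquad h^n=0,
\]
and similarly on $Y_n^+$. In particular $[P^+]\neq0$.

For $j<n$, the class $h^j$ is that of the preimage of a linear subspace. The flop maps this subvariety birationally to a sub-bundle $\cO(-1)^{\oplus(n-j)}$, which is its entire transform. So $\Phi(h^j)=(\hbar-h_+)^j$. Hence for a polynomial $\varpi$ in $h$ of degree $n$ with leading coefficient $c$,
\[
\Phi(\varpi(h))=\varpi(\hbar-h_+)-c\,(\hbar-h_+)^n .
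\]
Apply this to the polynomials for $[P]$ and $[Y_m]$.
\end{proof}

\subsection{The $\rho$-part}
The following is a variant of \cite[Proposition 1.2]{LZ}. We include a proof because we need a direct summand of the whole cohomology, for a non-split group.

\begin{prop}\label{prop:structure}
There is $t\in\TT$, with $t(\rho)=1$, such that the following holds for legs away from the places involved in $t$. Each $\cH^j_r$ is the direct sum of $\ker(t-1)$ and a subsheaf on which $t$ is locally nilpotent. The first summand vanishes unless $j=r(n-1)$. In that degree there is a Hecke equivariant isomorphism
\[
\ker(t-1)\cong\cA\otimes\rho(-m)^{\boxtimes r}.
\]
Under it, $\Phi_i$ is the transposition of two factors, $A_i$ is contraction with $\beta$, and $\Fr_1^*$ is the cyclic permutation composed with the Weil structure of one factor.
\end{prop}

\begin{proof}
\emph{Step 1: the choice of $t$.} By \cite{Laf02}, there are finitely many irreducible Weil sheaves of rank at most $n$ on $X'$, up to constant twist. So the semisimple ones of rank $n$ form finitely many families $\bigoplus\tau_i\otimes\alpha_i^{\deg}$, parametrized by tori. Each torus maps to $\Spec\TT$ by a finite morphism, so its image is closed. By Chebotarev, no sheaf other than $\rho$ gives the character of $\rho$. Only finitely many constant twists $\tau$ of $\rho$ satisfy $\sigma^*\tau\cong\tau^*$. Hence we can choose $t$ with $t(\rho)=1$ and $t(\tau)=0$ for every other semisimple $\tau$ satisfying $\sigma^*\tau\cong\tau^*$.

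\emph{Step 2: the decomposition.} Let $W$ be the Weil group of $X$. For a finite set $I$ and a representation $Q$ of $({}^LH)^I$, let $\mathcal K^j_{I,Q}$ be the stalk of the $j$th cohomology sheaf of shtukas, normalized as in \cite[\S12]{Laf18}. We use the following results.
\begin{itemize}
\item These spaces are functorial in $Q$ and compatible with fusion. Hecke operators act as the corresponding excursion operators (the identity ``$S=T$'') \cite{Laf18}.
\item The sheaves are inductive limits of local systems on $X^I$, and $\mathcal K^j_{I,Q}$ carries an action of $W^I$ \cite[\S6]{Xue}.
\end{itemize}
Let $\Spec\mathcal R$ be the scheme of abstract homomorphisms $W\to{}^LH$ over $\mathrm{Gal}(F'/F)$. Drinfeld's construction \cite[\S6]{LZ} uses only functoriality, fusion and the actions of $W^I$. It gives a $\GL_n$-equivariant $\mathcal R$-module $\mathcal M^j$ with
\[
\mathcal K^j_{I,Q}=(\mathcal M^j\otimes Q)^{\GL_n},
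\]
where $W^I$ acts through the universal homomorphism, and $t$ acts as an invariant function on $\Spec\mathcal R$.

Let $\mathcal J$ be the annihilator of a finite-dimensional $\GL_n$-stable subspace of $\mathcal M^j$. By the second result above, the universal homomorphism over $\mathcal R/\mathcal J$ is continuous on $\pi_1(X_{\bar k})$, with matrix entries in a finite-dimensional space. So $\mathcal R/\mathcal J$ is of finite type, and its points and tangent vectors are continuous homomorphisms. By Step 1, $t$ takes only the values $0$ and $1$ on its spectrum. The locus $t=1$ is empty or is the orbit $\GL_n/\{\pm1\}$ of the point given by $(\rho,\beta)$.

This locus is reduced because $\rH^1(W,\mathrm{ad})=0$. Indeed, $\rH^0(X_{\bar k},\mathrm{ad})=0$, since $W$ acts on the scalar matrices through $\eta$, and $\rH^1(X_{\bar k},\mathrm{ad})$ is pure of weight one. Thus $\mathcal M^j$ is the direct sum of an equivariant sheaf on the orbit and a module on which $t$ is locally nilpotent.

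If $-1$ acts trivially on $Q$, it follows that $\ker(t-1)\subset \mathcal K^j_{I,Q}$ is $\cA^j\otimes Q$, with $\cA^j$ independent of $I$ and $Q$. Taking $I=\varnothing$ gives $\cA^0=\cA$ and $\cA^j=0$ for $j\neq0$. Up to shift and twist, $\nu^r_*\cH^j_r$ is the case $Q=(\mathrm{Ind}_{\GL_n}^{{}^LH}\mathrm{Std})^{\boxtimes r}$. This gives the decomposition and the isomorphism.

\emph{Step 3: signs.} The operators $A_1$ and $C_1$ come from morphisms in the Satake category, so they are multiples of evaluation and coevaluation. Scale the isomorphisms so that $A_1$ is contraction with $\beta$. By \eqref{eq:AC}, $C_1$ is then \emph{minus} the coevaluation.

The permutation and partial Frobenius operators of \cite{Laf18} are induced by $\Phi_i$ and $\Fr_1$, up to conventional signs which do not depend on the curve. For $\Phi_i$ the sign is $+$, because $A_1\Phi_1=-A_1$ by Lemma \ref{lem:flop} and $\beta$ is antisymmetric. Permuting the legs now gives the description of every $A_i$.

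For $\Fr_1$ we may assume $r=2$, since it commutes with annihilating two other legs. We may also use a curve with a split place $w$ of degree one. In the fiber over $(w,\sigma w)$, the locus $P_1$ meets $\Fr_1^{-1}(P_1)$ transversally, in the pairs $(\cF_0,\cF_1)$ defined over $k$. So $A_1\Fr_1^*C_1=T_w$. In the formalism, the minus sign in $C_1$ cancels against the antisymmetry of evaluation. So this composite is the unknown sign times the excursion operator, which equals $T_w$. Hence this sign is also $+$.
\end{proof}

\subsection{Twisted coefficients}\label{ss:twistedcoh}
Let $(S,\chi)$ be a twist with $R=E$. Let $U\subsetneq X'$ be a $\sigma$-stable dense open avoiding $S$ and the places involved in $t$. Put
\[
M_c=\rH^1_c(U_{\bar k},\rho\otimes\cL_\chi),\qquad (y,y')=(-1)^m\int_U\beta(y\cup\sigma^*y').
\]
This form is symmetric, and Frobenius acts by an isometry $\sF$.

Proposition \ref{prop:structure} also applies to $\rho^*$, with the transpose of $t$, the space $\ol\cA$, and the pairing $\beta^*$ dual to $\beta$. Explicitly, $\beta^*(u',w')=\sum_a\langle u_a,u'\rangle\langle w_a,w'\rangle$ for bases with $\beta(u_a,w_b)=\delta_{ab}$. Then $\sigma^*$ and $\beta$ give an $\sF$-equivariant isometry $M_c\cong\rH^1_c(U_{\bar k},\rho^*\otimes\cL_\chi^{-1})$. We use it to identify the two spaces. The cup product pairing between them becomes $(-1)^m(\,,)$.

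\begin{cor}\label{cor:coh}
The space $\rH^{nr}_c(\Sht^r_U,\cL_\chi^{\boxtimes r})$ is the direct sum of $\ker(t-1)=\cA\otimes M_c^{\otimes r}$ and a subspace on which $t$ is locally nilpotent. On the first summand:
\begin{enumerate}
\item $\Phi_i$ is minus the transposition, and $A_i$ is $(-1)^m$ times contraction with $(\,,)$.
\item $\Fr_1^*(y_2\otimes\cdots\otimes y_r\otimes y_1)=-q^m\,\sF y_1\otimes y_2\otimes\cdots\otimes y_r$.
\item The cup product of $\varphi\otimes y_1\otimes\cdots\otimes y_r$ with a class $\varphi'\otimes y'_1\otimes\cdots\otimes y'_r$ in the summand for $\rho^*$ and $\chi^{-1}$ is $\int_{[H]}\varphi\varphi'\cdot\prod_i(y_i,y_i')$.
\end{enumerate}
\end{cor}
\begin{proof}
The compactly supported cohomology of $\rho\otimes\cL_\chi$ lies in degree one. The Leray spectral sequence and the K\"unneth formula, with its Koszul signs, give everything except (3).

By Schur's lemma, the cup product on the fibers of $\pi$ is $B_r(\varphi,\varphi')$ times the natural pairing of $\rho^{\boxtimes r}$ with $(\rho^*)^{\boxtimes r}$, for some bilinear form $B_r$. Since $C_1$ is both the transpose of $A_1$ and minus the coevaluation, we have $B_r=-B_{r-2}$. So $B_r(\varphi,\varphi')=(-1)^{r/2}\int\varphi\varphi'$. This sign cancels the Koszul sign $(-1)^{r(r-1)/2}$.
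\end{proof}

\section{Special cycles}\label{sec:cyc}

We now define special cycles with coefficients in a twist, show that they give Clifford traces, and bound their denominators.

\subsection{Weighted cycles}\label{ss:weighted}
Let $(S,\chi)$ be a twist, $\Sigma\supset S$ a finite nonempty set of places, and $U=X'\smallsetminus\nu^{-1}\Sigma$. Let $T$ be a non-singular Hermitian $m\times m$ matrix which is unimodular outside $\Sigma$. Let $\cZ^r(T)$ classify points $\cF_\bullet$ of $\Sht^r_U$ together with an $m$-tuple $e$ of sections over $U$ with Gram matrix $T$. The sections are required to be regular on $U$ in every $\cF_i$, and compatible with $\cF_r\cong{}^\tau\cF_0$.

Over $U$, each $\cF_i$ is the orthogonal sum of the span of $e$ and a Hermitian bundle of rank $m$, in which the modifications take place. So $\cZ^r(T)$ is a disjoint union of stacks of unitary shtukas of rank $m$ with level structure at $\Sigma$. It is smooth of dimension $mr$. Its components with a given bound on the poles of $e$ are finite and unramified over $\Sht^r_U$.

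Let $\phi\in\cS(V_\Sigma^m,R)$ be such that $\chi(\det h)\phi(h^{-1}e)$ is right $K_\Sigma$-invariant in $h$. Pass to the $K_\Sigma$-torsor of full level structures at $\Sigma$. There $e$ defines a vector $e_\Sigma\in V^m_\Sigma$, and $\mathcal N_i=\det\cF_i\otimes(\det\cF^0)^{-1}$ is a point of $J_S$. The multiplicativity and the Weil structure of $\mathcal C_\chi$ give a trivialization
\[
\textstyle\bigotimes_i(\cL_\chi)_{x_i}=(\mathcal C_\chi)_{{}^\tau\mathcal N_0}\otimes(\mathcal C_\chi)_{\mathcal N_0}^{-1}\xrightarrow{\ \sim\ }R .
\]
Its product with $\phi(e_\Sigma)$ is $K_\Sigma$-invariant, so it descends to a \emph{weight} $\pi^*\cL_\chi^{\boxtimes r}\to R$ on $\cZ^r(T)$. Integrating against the weight gives a functional
\[
Z_r(T,\phi,\chi)\colon\rH^{nr}_c(\Sht^r_U,\cL_\chi^{\boxtimes r})\to R[1/\ell].
\]
These functionals are compatible with shrinking $U$, if $\phi$ is extended by $\phi^0$. They have the following further properties.
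\begin{enumerate}
\item[(Z1)] For $r=0$, the functional is $\varphi\mapsto\int_{[H]}\varphi(h)\chi(\det h)\sum_e\phi(h^{-1}e)\,dh$, the sum being over $e\in V^m$ with Gram matrix $T$.
\item[(Z2)] At a place $v\in\Sigma$ where $\chi$ is unramified, composing with a Hecke operator amounts to changing $\phi_v$, by the same rule for all $r$. This is because $H(F_v)$ acts on the tower of level structures and the construction is equivariant.
\item[(Z3)] For $g\in G(F_\Sigma)$, the class of the Fourier coefficient $(Z^r)_T(g)$ on $\Sht_U^r$ is $Z_r(T,\omega(g)\phi^0,1)$.
\end{enumerate}
To see (Z3), we may take $g$ in the Siegel parabolic. Then the cycle $\cZ^r_\cE(a)$ in question restricts to the open and closed part of $\cZ^r(T)$ on which $\omega(g)\phi^0$ is nonzero. It is smooth of the expected dimension, so its virtual class is its fundamental class. Its coefficient in $Z^r$ is the value of $\omega(g)\phi^0$; compare \cite[\S4]{FYZ2}.

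\subsection{The Clifford relation}

\begin{prop}\label{prop:cliff}
Write $Z_r=Z_r(T,\phi,\chi)$, with $R=E$. Then
\[
Z_r\circ\Phi_i=Z_r-(-1)^mZ_{r-2}\circ A_i,\qquad Z_r\circ\Fr_1^*=q^mZ_r .
\]
If $\Sigma$ contains the places involved in $t$, then for each $\varphi\in\cA$ the forms $Z_r(\varphi\otimes-)$ are a Clifford trace on $M_c$.
\end{prop}
\begin{proof}
Let $\cZ'$ be defined like $\cZ^r(T)$, but without requiring $e$ to be regular in $\cF_i$. Both $\cZ'$ and the weight are pulled back from the stack that forgets $\cF_i$. So the flop of $[\cZ^r(T)]$ is a class supported on $\cZ'$, and it suffices to compute this class.

Outside $P_i$ we have $\cF_i\supset\cF_{i-1}\cap\cF_{i+1}$. Hence $\cZ'=\cZ^r(T)\cup P'$ as a set, where $P'$ is the pullback of the bundle $P_i$ to $U\times\cZ^{r-2}(T)$. We have
\[
\dim P'=(n-1)+1+m(r-2)=mr .
\]
So the flop of $[\cZ^r(T)]$ is $[\cZ^r(T)]$ plus a combination of the components of $P'$, and the coefficients can be computed \'etale locally.

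The map to the local model depends on a trivialization of a bundle near the legs. Choose one which, along $\cZ^r(T)$, respects the orthogonal decomposition. The local model theorem in rank $m$ then identifies $\cZ^r(T)\to\Sht^r$ near $P_i$ with the product of $Y_m\subset Y_n$ and an inclusion of smooth varieties coming from the remaining coordinates. By Lemma \ref{lem:flop}, every coefficient is $-(-1)^m$. On $P'$ the weight is pulled back from $\cZ^{r-2}(T)$. This proves the first identity.

The map $\Fr_1$ preserves $\cZ^r(T)$ and its weight. There it is the partial Frobenius of a stack of shtukas whose first leg contributes $m$ to the dimension, so it is finite of degree $q^m$. This proves the second identity. By Corollary \ref{cor:coh}, the two identities become \eqref{eq:C} and \eqref{eq:F}.
\end{proof}

\subsection{Denominators}
Fix a lattice $\rho_\cO\subset\rho$ on which $\beta$ is integral, and a dense open $U_0$ avoiding the places involved in $t$.

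\begin{lemma}\label{lem:denom}
Fix $r$ and $\varphi\in\cA$. There is an integer $b$ with the following property. Let $U\subset U_0$, $T$, $\phi$ and $(S,\bchi)$ be as in \S\ref{ss:weighted}, with values in $R=\cO[\Delta]$. Let $y_1,\dots,y_r\in\rH^1_c(U_{\bar k},\rho_\cO\otimes\cL_{\bchi})$. Then the numbers $Z_r(T,\phi,\chi)(\varphi\otimes y_1\otimes\cdots\otimes y_r)$, for the specializations $\chi$ of $\bchi$ along the maps $R\to E$, are the specializations of one element of $\ell^{-b}R$.
\end{lemma}
\begin{proof}
Consider the space of morphisms $\rho^{\boxtimes r}[-r(n-1)]\to R\pi_!E$ over $U_{0,\bar k}^r$, defined as the colimit over open substacks of finite type. It has a finite filtration whose graded pieces are subquotients of the groups $\mathrm{Ext}^a(\rho^{\boxtimes r},\cH_r^{r(n-1)-a})$. By Proposition \ref{prop:structure}, its $t$-invariant part is $\cA$. The morphism corresponding to $\varphi$ induces the embedding $\varphi\otimes-$ of Corollary \ref{cor:coh}, for every $U$ and every twist.

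This morphism comes from one open substack $Y$ of finite type, and so from its coarse space $\underline Y$. A fixed multiple of it is defined with coefficients in $\cO$. Tensor that multiple with $\cL_{\bchi}^{\boxtimes r}$ and apply $\rH_c^*(U^r_{\bar k},-)$. We find that a fixed multiple of $\varphi\otimes y_1\otimes\cdots\otimes y_r$ comes from $\rH^{nr}_c(\underline Y_U,\cL_{\bchi}^{\boxtimes r})$, with coefficients in $R$. The weight is $R$-valued and $\cZ^r(T)\to\Sht^r_U$ is representable. So the only other denominators are the orders of automorphism groups of points of $Y$, and these are bounded.
\end{proof}

\section{The Rallis inner product formula}\label{sec:rallis}

Here we prove the case of no legs, for every twist. We avoid the regularized Siegel--Weil formula by using test functions of regular support, a device also used in \cite{LL}.

\subsection{The twisted formula}

\begin{prop}\label{prop:rallis}
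Let $f,f'$ have parameter $\rho$, and let $(S,\chi)$ be an $E$-valued twist. Then
\[
\langle\theta_{S,\chi}(f),\theta_{S,\chi}(f')\rangle=q^{n^2(g_X-1)}\,L^S(0,\rho\otimes\cL_\chi)\,\langle f,f'\rangle,
\]
where $L^S$ omits the Euler factors above $S$.
\end{prop}
\begin{proof}
Put $f_\chi=f\cdot(\chi\circ\det)^{-1}$, and define $f'_\chi$ similarly. Let $G^\square=U(n,n)\supset G\times G$. For $\xi\in\cS(V_\A^n)$, let $\Theta^\square(g,h;\xi)$ be the theta kernel for $G^\square\times H$. Let $\Eis(g,s;\xi)$ be the Siegel Eisenstein series attached to $g\mapsto\omega(g)\xi(0)$. It is holomorphic at $s=0$, which lies on the unitary axis \cite[VI.2.1]{MW}. Put
\[
b(s)=\prod_{i=1}^nL(2s+i,\eta^i),\qquad \kappa=q^{n^2(g_X-1)}b(0).
\]
Fix a split place $v\notin S$. Let $\xi$ be $\phi_{S,\chi}\otimes\ol{\phi_{S,\chi}}$ away from $v$, and arbitrary at $v$. Define
\begin{align*}
I(\xi)&=\int_{[H]}\int_{[G]^2}f_\chi(g_1)\ol{f'_\chi(g_2)}\,\Theta^\square((g_1,g_2),h;\xi)\,dg_1dg_2\,dh,\\
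J(\xi)&=\kappa\int_{[G]^2}f_\chi(g_1)\ol{f'_\chi(g_2)}\,\Eis((g_1,g_2),0;\xi)\,dg_1dg_2 .
\end{align*}
The inner integral in $I$ is a sum of products of theta lifts. These are cuspidal by Lemma \ref{lem:cusp}, so $I$ converges. Both $I$ and $J$ are $H_v$-invariant.

\emph{Step 1: regular support.} Suppose $\xi_v$ is supported on tuples with non-singular Gram matrix. We claim that
\begin{equation}\label{eq:SW}
\int_{[H]}\Theta^\square(g,h;\xi)\,dh=\kappa\Eis(g,0;\xi)\qquad\text{for all }g\in G^\square(\A),
\end{equation}
with absolute convergence. By weak approximation we may assume $g_v=1$, and after changing $\xi$ away from $v$ we may assume $g=1$. The singular Fourier coefficients of both sides then vanish.

A non-singular $T$ of size $n$ contributes $\prod_uO_u$ to the left side. Here $O_u=\int_{H_u}\xi_u(h^{-1}e)\,dh$ for a local tuple $e$ with Gram matrix $T$, and $O_u=0$ if there is none; we have used the Hasse principle. It contributes $q^{-n^2(g_X-1)}\prod_uW_{T,u}(s)$ to the Eisenstein series, where the $W_{T,u}$ are the local Whittaker integrals for the measures giving integral points volume one. For almost all $u$ we have $W_{T,u}(s)=b_u(s)^{-1}$.

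For every $u$, Fourier inversion shows that $W_{T,u}(0)$ is the integral of $\xi_u$ over the fiber of the Gram map above $T$. This fiber is empty or an $H_u$-torsor. Its Haar measure is unchanged by a change of basis of the tuple, so we may compute it for unimodular $T$, where $K_u$ has volume $b_u(0)^{-1}$. So $W_{T,u}(0)=b_u(0)^{-1}O_u$, and \eqref{eq:SW} follows. Thus $I(\xi)=J(\xi)$ for all $\xi_v$ in the $G^\square_v$-module generated by the functions of regular support.

\emph{Step 2: arbitrary support.} As in \eqref{eq:GJ}, identify $\cS(V_v^n)$ with $\cS(M_{n\times2n}(F_v))$, and filter by rank. The stratum of rank $j<n$ contributes no $H_v$-homology, since after Frobenius reciprocity the factor $\GL_{n-j}$ of the stabilizer acts by the nontrivial character $|\det|^{j-n}$. So the $H_v$-coinvariants come from the open stratum. They form the representation of $\GL_{2n}(F_v)$ unitarily induced from the trivial character of $\GL_n\times\GL_n$, which is irreducible \cite{Zel}. Functions of regular support have nonzero image in it, as their orbital integrals show. Hence $I=J$ for all $\xi_v$.

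\emph{Step 3: doubling.} Take $\xi=\phi_{S,\chi}\otimes\ol{\phi_{S,\chi}}$. Then $I(\xi)$ is the left side of the proposition. By the basic identity of the doubling method \cite{GPSR}, $J(\xi)$ is $\kappa\langle f,f'\rangle$ times the value at $s=0$ of a product of local zeta integrals. At $u\notin S$, the local integral is $L_u(s,\rho\otimes\cL_\chi)/b_u(s)$ \cite[\S3]{Li}. Neither computation depends on the characteristic. At $u\in S$, the function $\langle\omega(g)\phi_u,\phi_u\rangle$ is supported on $\GL_n(\cO_u)$, where it equals $\chi(\det g)\|\phi_u\|^2$. So the local integral is $\|\phi_u\|^2=\prod_{i=1}^n(1-q_u^{-i})=b_u(0)^{-1}$. The proposition follows.
\end{proof}

\section{Anticyclotomic deformations}\label{sec:def}

In this section we construct sequences of twists whose central values have a nonzero limit. Fix a finite set $\Sigma_0$ of places containing an inert place $u$ and a split place, and let $w_0\in X'$ lie above the latter. All twists will have $S\cap\Sigma_0=\varnothing$. Put $U_S=X'\smallsetminus\nu^{-1}(\Sigma_0\cup S)$.

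\subsection{Integral cohomology}\label{ss:integral}
For an $E$-valued twist $(S,\chi)$, let $M_\chi$ be $\rH^1$ of $X'_{\bar k}$ with coefficients in the middle extension of $\rho\otimes\cL_\chi$. It is pure of weight zero \cite{Del}. It is the quotient of $M_c$ by its radical, which has weight $-1$. By Lemma \ref{lem:unique}(1), Clifford traces on $M_c$ and on $M_\chi$ are the same. We have
\[
L^S(0,\rho\otimes\cL_\chi)=e_S(\chi)\det(1-\sF\mid M_\chi),\qquad
e_S(\chi):=\prod_{w\mid S}\det\big(1-\Frob_w\mid(\rho\otimes\cL_\chi)^{I_w}\big)\neq0 .
\]

For a twist $(S,\bchi)$ with values in $R=\cO[\Delta]$, put
\[
M^+=\rH^1\big((X'\smallsetminus w_0)_{\bar k},\ j_!(\rho_\cO\otimes\cL_{\bchi})\big),\qquad j\colon U_S\hookrightarrow X'\smallsetminus w_0 .
\]
The curve is affine and the sheaf is extended by zero at $\sigma w_0$. So the other cohomology groups vanish, also modulo the maximal ideal of $R$. Hence $M^+$ is free over $R$ and commutes with change of ring. Since $\sigma$ exchanges $w_0$ with a point of extension by zero, the formula of \S\ref{ss:twistedcoh} defines a symmetric form on $M^+$, compatible with the map from $\rH^1_c$.

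After specializing $\bchi$ to $\chi$, the module $M^+$ is the orthogonal sum of $M_\chi$ and boundary terms of weights $\pm1$. On the boundary terms $\det(1-\sF)=e_0(\chi)e_S(\chi)$, where $e_0(\chi)\ne0$ is a product of local factors at $\Sigma_0$ and does not depend on $S$. By \eqref{eq:restrict},
\begin{equation}\label{eq:Xiplus}
\Xi_{M^+}\ \text{specializes on $M_c$ to}\ e_0(\chi)\,e_S(\chi)\,\Xi_{M_\chi}.
\end{equation}

\subsection{Sequences of twists}\label{ss:seq}
Let $(S_1,\chi_1)$ be an $\cO$-valued twist. Put $\tau=\rho\otimes\cL_{\chi_1}$, $U=U_{S_1}$ and $\Gamma=\pi_1(U)$. Call $\gamma\in\Gamma$ \emph{good} if it acts trivially on $\Z_\ell(1)$ and $\tau(\gamma)-1$ is invertible. Then $\tau^*(\gamma)-1$ is also invertible.

Given a good $\gamma$, use Chebotarev to choose places $w_N$ of $U$, lying over split places $v_N$, such that $\Frob_{w_N}\to\gamma$ in $\Gamma$ and $\ell^N\mid q_{v_N}-1$. Then
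\begin{equation}\label{eq:euler}
e_{\{v_N\}}(\chi_1)\longrightarrow\det(1-\tau(\gamma))\det(1-\tau^*(\gamma))\ne0 .
\end{equation}
Let $h$ be the order of the group $J_\varnothing(k)$. Multiplication by $h$ maps $J_{\{v_N\}}(k)$ into its inertia subgroup $k(v_N)^\times/\{\pm1\}$. So there is a homomorphism
\[
\lambda_N\colon J_{\{v_N\}}(k)\to\Z/\ell^N
\]
mapping the inertia subgroup onto $h\Z/\ell^N$. Let $\bchi_N=\chi_1\cdot[\lambda_N]$, a twist for $S_1\cup\{v_N\}$ with values in $R_N=\cO[\Z/\ell^N]$. Let $M_N^+$ be its module from \S\ref{ss:integral}, and put
\[
L_N=\det(1-\sF\mid M_N^+)\in R_N .
\]

We write $R_N=\Lambda/((1+\varepsilon)^{\ell^N}-1)$ with $\Lambda=\cO[[\varepsilon]]$. These ideals tend to zero in the compact ring $\Lambda$. So it makes sense for a sequence of elements of the rings $R_N$ to converge in $\Lambda$, and every such sequence has a convergent subsequence.

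\begin{prop}\label{prop:nonvan}
Suppose that $\chi_1$ is ramified and $\dim M_{\chi_1}^\sF$ is even. Then $\gamma$ can be chosen so that a subsequence of $(L_N)$ has a nonzero limit in $\Lambda$.
\end{prop}

We choose $\gamma$ in \S\ref{ss:height} and finish the proof in \S\ref{ss:nonvan}.

\subsection{A nondegenerate height pairing}\label{ss:height}
Put $\mathsf S=\rH^1(\Gamma,\tau)$ and $\mathsf S'=\rH^1(\Gamma,\tau^*)$. By weights, both are isomorphic to $M^\sF_{\chi_1}$. Represent their elements $y,y'$ by cocycles, depending linearly on the class.

For every place $w$ of $F'$, with decomposition group $G_w$, all the groups $\rH^i(G_w,\tau)$ and $\rH^i(G_w,\tau^*)$ vanish. Indeed, the sheaf either is unramified of weight $-1$ at $w$ or has no inertia invariants there. So $y|_{G_w}=da_w$ for a unique $a_w\in\tau$.

The group $\rH^2(\Gamma,E(1))$ injects into the sum of the local groups, by Kummer theory and the finiteness of $\mathrm{Pic}(U)$. Hence $y\cup y'=dc$ for a continuous cochain $c=c_{y,y'}$, which we take to be bilinear in $y,y'$. Then
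\[
m_w=c|_{G_w}-a_w\cup y'
\]
is a cocycle, with a class in $\rH^1(G_w,E(1))=E$. After adding Kummer classes of units on $U$ to $c$, we may assume that this class vanishes for all $w\notin U$ except the place above $u$.

For good $\gamma$, put
\[
\mu_\gamma(y,y')=c(\gamma)-\big\langle(\tau(\gamma)-1)^{-1}y(\gamma),\,y'(\gamma)\big\rangle .
\]
The same formula applied to $\Frob_w$, for $w\in U$, gives $m_w(\Frob_w)$. Fix $s$ in the geometric fundamental group of $\nu(U)$ with $s\notin\Gamma$.

\begin{lemma}\label{lem:height}
Under the hypotheses of Proposition \ref{prop:nonvan}, there is a good $\gamma$ for which $\mu_\gamma-\mu_{s\gamma s^{-1}}$ is a perfect pairing between $\mathsf S$ and $\mathsf S'$.
\end{lemma}
\begin{proof}
Some inertia element $\gamma_0$ acts on $\tau$ by a scalar $\zeta\ne1$ of odd order. It is good. Let $\Gamma_1$ be the kernel of $\Gamma$ on $\tau\oplus E(1)$. Since $\sigma^*\tau\cong\tau^*$, it is normalized by $s$. The element $\gamma_0$ is central in $\Gamma/\Gamma_1$, so this group has no cohomology with coefficients in $\tau$ or $\tau^*$. Hence restriction to $\Gamma_1$ is injective on $\mathsf S$ and $\mathsf S'$.

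Evaluation of cocycles gives a homomorphism
\[
\Gamma_1\to\Hom(\mathsf S,\tau)\oplus\Hom(\mathsf S',\tau^*).
\]
The span of its image is a $\Gamma$-submodule. The modules $\tau$ and $\tau^*$ are irreducible, and they are not isomorphic because $\zeta\ne\zeta^{-1}$. By the injectivity just noted, the span is therefore the whole target.

For $\delta\in[\Gamma_1,\Gamma_1]$, put $B_\delta(y,y')=c_{y,y'}(\delta)$. This is additive in $\delta$, and $\mu_{\delta\gamma}=\mu_\gamma+B_\delta$. The equation $dc=y\cup y'$ gives
\[
B_{[\gamma_1,\gamma_2]}(y,y')=\langle y(\gamma_2),y'(\gamma_1)\rangle-\langle y(\gamma_1),y'(\gamma_2)\rangle .
\]
By the previous paragraph, the $B_\delta$ span the space of all pairings. As they form a group, they are Zariski dense in it.

Identify $\mathsf S$ with $\mathsf S'$ using $s$ and $\beta$. The last display and Schur's lemma show that $B_{s\delta s^{-1}}=\alpha B_\delta^{\mathrm t}$, for a scalar $\alpha$ independent of $\delta$. So replacing $\gamma_0$ by $\delta\gamma_0$ adds $B_\delta-\alpha B_\delta^{\mathrm t}$ to the pairing in the lemma. The polynomial $\det(B-\alpha B^{\mathrm t})$ is nonzero: take $B$ symmetric if $\alpha\ne1$, and alternating if $\alpha=1$, using that $\dim\mathsf S$ is even. It is the top-degree part of the determinant of the new pairing. By density, some $\delta\gamma_0$ works.
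\end{proof}

\subsection{Proof of Proposition \ref{prop:nonvan}}\label{ss:nonvan}
Take $\gamma$ as in Lemma \ref{lem:height}. Below, ``bounded'' means bounded independently of $N$ and of an auxiliary integer $i$. Put $U_N=U\smallsetminus\nu^{-1}(v_N)$, and view $\lambda_N$ as a homomorphism on $\pi_1(U_N)$. Conjugation by $s$ changes its sign, and it vanishes on the decomposition group above the inert place $u$.

\subsubsection{Lifting Selmer classes}
The complex $\mathcal K_N=[M_N^+\xrightarrow{1-\sF}M_N^+]$, in degrees $1$ and $2$, computes the cohomology over $k$ of the sheaf defining $M_N^+$. Its cohomology modulo the maximal ideal has bounded dimension. Indeed, the twist by $\lambda_N$ is residually trivial, and removing a closed point changes each dimension by at most $n$. After discarding acyclic summands and passing to a subsequence, $\mathcal K_N$ is therefore given by a square matrix $D_N$ of fixed size. We may assume that $D_N$ converges to a matrix $D$ over $\Lambda$, and that $L_N$ converges to a unit multiple of $\det D$.

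Suppose $\det D=0$. Choose a vector $\xi$ over $\Lambda$ with $D\xi=0$ and $\xi\not\equiv0\bmod\varepsilon$. Fix $i$ and take $N$ large. Then $\xi$ defines a class in $\rH^1(\mathcal K_N\otimes\Lambda/(\ell^i,\varepsilon^2))$. Its reduction modulo $\varepsilon$ has order at least $\ell^{i-O(1)}$.

By \eqref{eq:euler} and the vanishing of the local cohomology, the cone of $\mathcal K_N/\varepsilon\to R\Gamma(U,\tau_\cO)$ has cohomology of bounded exponent. The torsion in $\rH^*(U,\tau_\cO)$ is finite. So a bounded multiple of our class, viewed in $\rH^1(U,\tau_\cO/\ell^i)$, comes from a class $y_i\in\rH^1(U,\tau_\cO)$, and the images of the $y_i$ in $\mathsf S$ stay bounded away from zero. By construction $y_i\bmod\ell^i$ lifts modulo $\varepsilon^2$ on $U_N$. This means that
\[
\lambda_N\cup y_i=d\kappa
\]
for a cochain $\kappa$ on $\pi_1(U_N)$ with values in $\tau_\cO/\ell^i$.

\subsubsection{Reciprocity}
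Fix $y'\in\mathsf S'$, and form $c,a_w,m_w$ for the pair $(y_i,y')$. At the places outside $U_N$, these cochains and the local trivializations of $y'$ have bounded denominators, again by \eqref{eq:euler}. After multiplying by a bounded power of $\ell$, we may treat them as integral. The cochain $\kappa\cup y'+\lambda_N\cup c$ is a $2$-cocycle with values in $\cO/\ell^i(1)$, so its local invariants sum to zero. On $G_w$ it equals
\[
(\kappa+\lambda_N\cup a_w)\cup y'+\lambda_N\cup m_w .
\]
The first term is the product of a cocycle and a coboundary. The second has invariant zero at the places outside $U$, by the normalization of $c$ and the vanishing of $\lambda_N$ above $u$. Only $w_N$ and $\sigma w_N$ remain.

At these two places $m_w$ is unramified. So, up to a common sign, the invariant is $m_w(\Frob_w)$ times the value of $\lambda_N$ on the generator of tame inertia given by a fixed basis of $\Z_\ell(1)$. The two values of $\lambda_N$ are opposite and have bounded valuation. We conclude that
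\[
m_{w_N}(\Frob_{w_N})-m_{\sigma w_N}(s\Frob_{w_N}s^{-1})\equiv0\pmod{\ell^{i-O(1)}} .
\]
Let $i$ and $N$ tend to infinity along a subsequence for which $y_i\to y\ne0$. We obtain $(\mu_\gamma-\mu_{s\gamma s^{-1}})(y,y')=0$ for all $y'$. This contradicts Lemma \ref{lem:height}. \qed

\section{Inner products of higher theta lifts}\label{sec:proof}

We now combine the preceding sections. Fix $f,f'$ as in Theorem \ref{thm:main}, and put $c_0=q^{n^2(g_X-1)}\langle f,f'\rangle$.

\subsection{Reduction to non-singular coefficients}

\begin{lemma}\label{lem:poincare}
There are finitely many $c_i\in\C$, $g_i\in G(\A)$ and non-singular $T_i$ such that
\[
\int_{[G]}f\,\Psi=\sum_ic_i\Psi_{T_i}(g_i)\qquad\text{for every function $\Psi$ on $\Bun_G(k)$.}
\]
\end{lemma}
\begin{proof}
All the functionals involved are finitely supported. By linear algebra, it suffices to show that $\int f\Psi=0$ whenever all non-singular coefficients of $\Psi$ vanish. Let $v$ be a split place, and let $N_v\cong M_m(F_v)$ be the Siegel unipotent group. Take $\alpha\in\cS(N_v)$ nonzero, with Fourier transform supported on non-singular matrices.

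Convolution with $\alpha$ kills every $G_v$-translate of $\Psi$. At points with $g_v=1$ this follows from the Fourier expansion, and at other points from weak approximation. By purity, $f$ generates an irreducible unitary principal series of $G_v$. If $\int f\Psi\ne0$, its contragredient is a quotient of the representation generated by $\Psi$, so it is killed by $\alpha$. But a principal series contains $\cS(N_v)$ as an $N_v$-submodule, and $\alpha$ does not kill that.
\end{proof}

Fix such expressions for $f$ and $f'$. Take $\Sigma_0$ as in \S\ref{sec:def}, and so large that it contains the places involved in $t$, all $T_i$ are unimodular outside it, and all $g_i$ can be taken in $G(F_{\Sigma_0})$. Any larger set will do as well. For a twist $(S,\chi)$, define a functional on $\rH_c^{nr}(\Sht^r_{U_S},\cL_\chi^{\boxtimes r})$ by
\[
Z_r(f;S,\chi)=\sum_ic_i\,\chi(\det g_i)^{-1}\,Z_r(T_i,\omega(g_i)\phi_{S,\chi},\chi).
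\]
Define $\ol Z_r(f';S,\chi)$ in the same way from $f'$, but conjugating the coefficients and the Schwartz functions, and inverting $\chi$.

By modularity and (Z3), $Z_r(f;\varnothing,1)$ and $\ol Z_r(f';\varnothing,1)$ are the classes of $\vartheta^r(f)$ and $\ol{\vartheta^r(f')}$. By (Z1), $Z_0(f;S,\chi)$ is integration against $\theta_{S,\chi}(f)$. We will not need any modularity statement for the twisted cycles with $r>0$.

\subsection{The discrepancy}
Let $\varphi$ run through an orthonormal basis of $\cA$. For an $E$-valued twist, put
\[
\cP_{S,\chi}(y_\bullet;y'_\bullet)=\sum_\varphi Z_r(f;S,\chi)(\varphi\otimes y_\bullet)\cdot\ol Z_{r'}(f';S,\chi)(\ol\varphi\otimes y'_\bullet).
\]
By Proposition \ref{prop:cliff}, applied to $\rho$ and to $\rho^*$, this is a double trace on $M_\chi$. So is
\[
\cD_{S,\chi}=\cP_{S,\chi}-c_0\,e_S(\chi)\,\Xi_{M_\chi}.
\]

\begin{lemma}\label{lem:D}
\leavevmode
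\begin{enumerate}
\item If $\dim M_\chi^\sF$ is zero or odd, then $\cD_{S,\chi}=0$.
\item If $\chi$ is unramified at $v\in S$, then $\cD_{S,\chi}=e_{\{v\}}(\chi)\,\cD_{S\smallsetminus\{v\},\chi}$.
\end{enumerate}
\end{lemma}
\begin{proof}
The $(0,0)$ term of $\cP_{S,\chi}$ is $\langle\theta_{S,\chi}(f),\theta_{S,\chi}(f')\rangle$. So that of $\cD_{S,\chi}$ vanishes by Proposition \ref{prop:rallis}, and (1) follows from Lemma \ref{lem:unique}.

In (2), the test function at $v$ is $\mathbf 1_{\GL_n(\cO_v)}$. By Tamagawa's identity it is obtained from $\mathbf 1_{M_n(\cO_v)}$ by the Hecke operator whose eigenvalue is the inverse of the standard local $L$-factor of $\GL_n$ at the center. By (Z2), this multiplies $Z_r(f;S\smallsetminus\{v\},\chi)$ on the $\rho$-part by $\det(1-\Frob_w\mid\rho\otimes\cL_\chi)$, for one of the two places $w$ above $v$. It multiplies $\ol Z_{r'}$ by the complex conjugate, which is the factor at $\sigma w$.
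\end{proof}

\begin{lemma}\label{lem:interp}
Let $(S_1,\chi_1)$, $\gamma$, $v_N$ and $\bchi_N$ be as in \S\ref{ss:seq}. Fix tuples $y_\bullet,y'_\bullet$ in $M_{\chi_1}$. There are elements $d_N\in R_N$ such that:
\begin{enumerate}
\item $d_N$ vanishes at each specialization $\chi$ of $\bchi_N$ for which $\cD_{S_1\cup\{v_N\},\chi}=0$;
\item the augmentations of the $d_N$ converge to a nonzero constant times $\cD_{S_1,\chi_1}(y_\bullet;y_\bullet')$.
\end{enumerate}
\end{lemma}
\begin{proof}
After scaling, the given vectors come from $\rH^1_c(U_{\bar k},\tau_\cO)$. This group is a quotient of $\rH^1_c(U_{N,\bar k},\tau_\cO)$. The obstruction to lifting further, to $\rH^1_c(U_{N,\bar k},\rho_\cO\otimes\cL_{\bchi_N})$, lies in $\rH^2_c(U_{N,\bar k},\rho_\cO\otimes\varepsilon\cL_{\bchi_N})$. This is a group of geometric coinvariants. It has bounded exponent, because the commutator subgroup of the geometric fundamental group acts trivially on $\cL_{\bchi_N}$ and has finite coinvariants on $\rho_\cO$. So fixed multiples of the vectors lift for every $N$.

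Evaluate $e_0(\chi)\,\cD_{S_1\cup\{v_N\},\chi}$ on the specializations of these lifts. The factors $e_0(\chi)$ come from an element of $R_N$. By Lemma \ref{lem:denom} and \eqref{eq:Xiplus}, the resulting values therefore come from an element of $\ell^{-b}R_N$, with $b$ independent of $N$. Let $d_N$ be $\ell^b$ times this element. Then (1) is clear, and (2) follows from Lemma \ref{lem:D}(2) and \eqref{eq:euler}.
\end{proof}

\subsection{Vanishing of the discrepancy}

\begin{thm}\label{thm:tensor}
If $\ell$ is admissible, then $\cP_{\varnothing,1}=c_0\,\Xi_M$.
\end{thm}
\begin{proof}
\emph{Step 1: ramified twists.} We show that $\cD_{S_1,\chi_1}=0$ whenever $\chi_1$ is ramified. By Lemma \ref{lem:D}(1), we may assume that $\dim M_{\chi_1}^\sF$ is even. Enlarge $\cO$ to contain the values of $\chi_1$. Choose $\gamma$ by Proposition \ref{prop:nonvan}, and form $d_N$ for arbitrary tuples $y_\bullet,y'_\bullet$.

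If $L_N$ does not vanish at a specialization $\chi$, then $M_\chi^\sF=0$, so $d_N$ vanishes there by Lemma \ref{lem:D}(1). Hence $L_Nd_N=0$ in $R_N$. Along a subsequence, $L_N\to L_\infty\ne0$ and $d_N\to d_\infty$ in $\Lambda$. Since $\Lambda$ is a domain, $d_\infty=0$. Its constant term is the limit of the augmentations of the $d_N$. So $\cD_{S_1,\chi_1}(y_\bullet;y'_\bullet)=0$.

\emph{Step 2: the trivial twist.} Take $(S_1,\chi_1)=(\varnothing,1)$. A good $\gamma$ exists because $\ell$ is admissible. Form $d_N$ again. By Step 1, it vanishes at every character of $\Z/\ell^N$ which is nontrivial on the subgroup $h\Z/\ell^N$. So $d_N$ is invariant under that subgroup, and its augmentation is divisible by the order of the subgroup. This order is a power of $\ell$ tending to infinity. By Lemma \ref{lem:interp}(2), $\cD_{\varnothing,1}=0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
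Let $U=U_\varnothing$. By Poincar\'e duality, the class of $\vartheta^r(f)$ is a functional on $\rH^{nr}_c(\Sht^r_U,E)$. By (Z2), (Z3) and Lemma \ref{lem:poincare}, its composite with $t$ is the class of $\vartheta^r(t_Gf)=\vartheta^r(f)$. So it kills the summand on which $t$ is locally nilpotent. By Proposition \ref{prop:cliff} and Lemma \ref{lem:unique}(1), it factors through $\cA\otimes M^{\otimes r}$.

Let $(e_i)$ be an orthonormal basis of $M$, lifted to $M_c$, and write $e_I=e_{i_1}\otimes\cdots\otimes e_{i_r}$. Consider the compactly supported class
\[
\sum_{\varphi}\sum_{I}Z_r(f;\varnothing,1)(\varphi\otimes e_I)\cdot\ol\varphi\otimes e_I\ \in\ \ol\cA\otimes M_c^{\otimes r}.
\]
It is fixed by the transpose of $t$, so it pairs to zero with the nilpotent summand. By Corollary \ref{cor:coh}(3), it therefore defines the same functional as $\vartheta^r(f)$. Thus the class of $\vartheta^r(f)$ is interior, and by symmetry so is that of $\ol{\vartheta^r(f')}$. Evaluating the latter on the displayed class and using Theorem \ref{thm:tensor}, we get
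\[
\big\langle\vartheta^r(f),\ol{\vartheta^r(f')}\big\rangle_U=\sum_I\cP_{\varnothing,1}(e_I;e_I)=c_0\sum_I\Xi_M(e_I;e_I).
\]
Finally, $\det(1-q^{-s}\sF\mid M)=L(s+\frac12,f)$ and $\dim M=2n(2g_X-2)$. Lemma \ref{lem:norm} completes the proof. \qed

\subsection{Proof of Corollary \ref{cor:main}}
By the product formula \cite{Lau}, the root number $\det(-\sF\mid M)$ is the value of the character $\det\rho(-\frac12)$ on $\omega_{X'}=\nu^*\omega_X$. The determinant of a conjugate self-dual sheaf of even rank is trivial on $\nu^*\mathrm{Pic}(X)$. So the root number is $1$, and the order of vanishing is even. Theorem \ref{thm:main} with $f'=f$ now gives the first assertion of (2).

In particular, the Clifford traces $Z_\bullet(f;\varnothing,1)(\varphi\otimes-)$ are not all zero. Lemma \ref{lem:unique}(2) gives (1). The rest of (2) follows because $\dim\Sel(\rho)$ is at most the order of vanishing. \qed

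\end{document}
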